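\documentclass[a4paper,reqno,10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,dsfont}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CH}{\operatorname{CH}\nolimits}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Log}{\mathcal{L}og}
\newcommand{\can}{\mathrm{can}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\one}{\mathds{1}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\Z}{\mathbf{Z}}
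\newcommand{\A}{\mathbf{A}}
\newcommand{\Gm}{\mathbf{G}_m}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Algebraic cycles and degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Chow groups are taken with rational coefficients. A cycle $\gamma$ on a smooth projective variety is \emph{smash-nilpotent} if one of its powers $\gamma\times\cdots\times\gamma$ is rationally equivalent to zero. Let $f:X\to B$ be a smooth projective morphism to a smooth connected complex variety. A relation between cycles that holds on a very general fibre of $f$ holds on every fibre, by specialisation. This paper is about the opposite direction.

Our results are conditional on one hypothesis, which involves only cohomology classes and is a special case of the Hodge conjecture. It is Grothendieck's Lefschetz standard conjecture \cite{Kleiman}:
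\begin{itemize}
\item[(B)] on every smooth projective complex variety, the inverses of the hard Lefschetz isomorphisms are induced by algebraic cycles.
\end{itemize}
Assuming (B), we show in Theorem \ref{T:family} that every cycle $\gamma$ on $X$ satisfies
\begin{equation}\label{E:family}
\gamma|_{X_b}\text{ is smash-nilpotent for one }b
\ \Longrightarrow\
\gamma|_{X_b}\text{ is smash-nilpotent for all }b.
\end{equation}
For a constant family, \eqref{E:family} is the theorem of Voevodsky \cite{Voevodsky} and Voisin \cite{Voisin1} that algebraically trivial cycles are smash-nilpotent.

The special fibre may also be singular. Let $x$ be a rational point of a smooth connected curve over a field $k$ of characteristic zero, and let $K$ be the function field of the curve. Ayoub \cite{AyoubSix} constructed a nearby cycle functor $\Psi_x$ from constructible Voevodsky motives over $K$ to those over $k$. Our main result, Theorem \ref{T:main}, is that under (B) every morphism $\gamma$ of such motives, with rational coefficients, satisfies
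\begin{equation}\label{E:main}
\Psi_x(\gamma)\text{ is $\otimes$-nilpotent}
\ \Longrightarrow\
\gamma\text{ is $\otimes$-nilpotent}.
\end{equation}
When $\gamma$ is an identity, \eqref{E:main} says that $\Psi_x$ is conservative. Thus \emph{the Lefschetz standard conjecture implies Ayoub's conservation conjecture} \cite{AyoubCons}.
\medskip

Vial \cite{Vial} proves Kimura's finite-dimensionality conjecture \cite{Kimura} and the standard conjectures for certain fibred varieties, starting from assumptions on the Chow groups of all the fibres. Most implications in the subject run this way, from Chow groups to cohomology. For instance, the conservation conjecture was known to follow from the conservativity of the Betti realisation, which is itself an open conjecture about rational equivalence; see \cite{AyoubSurvey, BondarkoCons}. Likewise, Voevodsky's conjecture that numerically trivial cycles are smash-nilpotent was derived by O'Sullivan from (B) together with the Bloch--Beilinson--Murre conjectures; see \cite{Kahn}, which also surveys the known cases. The closest earlier result in our direction is Voisin's theorem \cite{Voisin2} that the generalised Hodge conjecture implies the generalised Bloch conjecture for general complete intersections.

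With \eqref{E:family} and \eqref{E:main}, it is enough to understand a single fibre. In Section \ref{S:app} we deduce from (B) alone that:
\begin{itemize}
\item finite-dimensionality is invariant under deformation, and passes from the strata of a semistable degeneration to its smooth fibres (Theorem \ref{T:Kimura});
\item if one fibre of $f$ has finite-dimensional Chow groups, then all fibres do (Corollary \ref{C:fg});
\item Voevodsky's conjecture holds for all powers of a very general hypersurface, curve, polarised abelian variety or polarised K3 surface (Theorem \ref{T:Voev} and Corollary \ref{C:Voev}).
\end{itemize}
We do not prove (B). Nor do we deduce from it the conjectures of Kimura and Voevodsky for all varieties: the method gives nothing for a variety that cannot be deformed.
\medskip

The proof has three steps. In Section \ref{S:cyclic} we turn (B) into a statement about rational equivalence, namely that the non-invariant parts of the motives of certain cyclic covers are finite-dimensional. The algebraic classes we need are those expressing that the determinant of the cohomology is constant in a family. We combine them with a spreading argument of the kind used in \cite{Voisin2} and with a count of monodromy exponents. In Section \ref{S:affine} we deduce that, for a smooth affine variety, the map that forgets supports factors through a motive of a single parity. In Section \ref{S:curve} we observe that if a section of a motive over a curve vanishes at one point, then its exterior square has compact support on an auxiliary curve $\phi(t_1)\phi(t_2)=c$. Parity then forces the section to vanish, and a homotopical argument yields \eqref{E:main}.

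\subsection*{Notations.}
All fields have characteristic zero. We write $\DM(S)$ for the symmetric monoidal stable $\infty$-category of motives over $S$ with coefficients in $E=\Qb$, and $\DM_c(S)$ for its constructible objects. We use the six operations, continuity and the K\"unneth formulae \cite{AyoubSix, CD, JY}. For $p:X\to\Spec k$ we put $\RG(X,-)=p_*$ and $\RG_c(X,-)=p_!$, and we omit the coefficient when it is the unit $\one$. The map $\RG_c\to\RG$ is denoted $\can$. For $X$ smooth and projective, $\h(X)=\RG(X)$, and a class in $\CH^i(X)$ is a morphism $\one\to\h(X)(i)[2i]$. Over a field $k$, the objects of $\DM_c(k)$ are dualisable, and the $\h(X)(i)$ generate $\DM_c(k)$ as a thick subcategory.

Enlarging the base field or the coefficient field is faithful on $\DM_c(k)$. Our main results therefore hold equally with coefficients in $\Q$, and we may assume that all base fields contain $\Qb$.

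An object $A$ of $\DM_c(k)$ is \emph{even} if $\wedge^NA=0$ for some $N$, and \emph{odd} if $A[1]$ is even. A Chow motive is \emph{finite-dimensional} if it is the sum of an even and an odd motive. A morphism $\gamma$ is \emph{$\otimes$-nilpotent} if $\gamma^{\otimes N}=0$ for some $N$. It \emph{factors through} a morphism $u$ if it has the form $a\circ u\circ b$.

Recall that (B) implies, over $\C$, that the K\"unneth projectors are algebraic, that homological and numerical equivalence agree, and that homological motives form a semisimple abelian category \cite{Kleiman, Jannsen}.

\section{Kummer motives and nearby cycles}\label{S:prelim}

Let $\phi$ be a unit on a scheme. The direct image of $\one$ under the $\mu_m$-torsor $z^m=\phi$ is a sum of invertible motives $\K_\alpha(\phi)$, indexed by $\alpha\in\frac1m\Z/\Z$. These \emph{Kummer motives} are defined for all $\alpha\in\Q/\Z$ and are closed under tensor products. The \emph{exponent} of $\K_\alpha(\phi)$ along a prime divisor $D$ is $\mathrm{ord}_D(\phi)\,\alpha$. We have $\RG_c(\Gm,\K_\alpha(z))=0$ for $\alpha\neq0$.

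\begin{lemma}\label{L:clean}
Let $j:W\setminus D\to W$ be the complement of a simple normal crossing divisor in a smooth variety. If a Kummer motive $\K$ on $W\setminus D$ has non-zero exponent along a component $D_1$ of $D$, then $(j_*\K)|_{D_1}=0$.
\end{lemma}
\begin{proof}
The statement is local for the \'etale topology, so we may assume that $D$ is a union of coordinate hyperplanes in $\A^n$ and that $\K$ is an exterior product. The K\"unneth formula reduces us to $n=1$. There $j_*\K$ is a non-invariant eigenspace of the direct image of $j_*\one$ under $z\mapsto z^m$. The stalk of this direct image at $0$ is $\one\oplus\one(-1)[-1]$, on which $\mu_m$ acts trivially.
\end{proof}

\begin{lemma}\label{L:pure}
Assume in addition that $W$ is projective of dimension $n$, that $U=W\setminus D$ is affine, and that $\K$ has non-zero exponent along every component of $D$. Let $\widetilde U\to U$ be the cover defining $\K$. Then the identity of $M=\RG_c(U,\K)$ factors through $\can:\RG_c(\widetilde U)\to\RG(\widetilde U)$. In particular $M$ is a direct summand of $\h(Z)$ for a smooth projective $Z$. Over $\C$, its Betti realisation lies in degree $n$ and has dimension $(-1)^n\chi(U)$.
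\end{lemma}
\begin{proof}
By Lemma \ref{L:clean}, $j_!\K=j_*\K$, so $\RG_c(U,\K)=\RG(U,\K)$. This is the first assertion. For the second, take for $Z$ a smooth compactification of $\widetilde U$. The last follows from Artin's vanishing theorem and Poincar\'e duality.
\end{proof}

Let $t:W\to\A^1$ be a morphism of quasi-projective $k$-varieties, and let $i$ and $j$ be the inclusions of $\{t=0\}$ and $\{t\neq0\}$. Let $\Log$ be the logarithm motive on $\Gm$. It is a commutative algebra, and a filtered colimit of iterated extensions of the $\one(-a)$, $a\geq0$. With our coefficients, Ayoub's nearby cycle functor is
$$\Psi=\bigoplus_{\beta\in\Q/\Z}\Psi^\beta,\qquad
\Psi^\beta(\F)=i^*j_*\big(\F\otimes\K_{-\beta}(t)\otimes t^*\Log\big).$$
We call $\Psi^\beta$ the part of \emph{exponent} $\beta$. The formula shows that $\Psi$ is lax symmetric monoidal and that exponents add. By continuity, $\Psi(\F)$ depends only on the restriction of $\F$ to the generic fibre of $t$. Thus a rational place $x$ of a function field $K/k$ in one variable, with a chosen uniformiser $t$, gives a functor $\Psi_x:\DM(K)\to\DM(k)$ that preserves colimits. We use the following results of Ayoub \cite[\S\S3.5--3.6]{AyoubSix}, \cite[\S\S10--11]{AyoubEt}; see \cite{Preis} for an account in the language of $\infty$-categories.
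\begin{itemize}
\item[(N1)] $\Psi$ preserves constructibility. It commutes with smooth pullback, projective pushforward and extension of $k$.
\item[(N2)] If $t$ is smooth and $\F$ is dualisable on $W$, then $\Psi(j^*\F)=\Psi^0(j^*\F)=i^*\F$.
\item[(N3)] $\Psi$ commutes with exterior products over $\A^1$. In particular $\Psi_x$ is symmetric monoidal.
\item[(N4)] There is an exact triangle $i^*j_*\F\to\Psi^0(\F)\to\Psi^0(\F)(-1)$.
\item[(N5)] If $K'/K$ is finite and $x'$ is a rational place above $x$ whose uniformiser is a root of $t$, then $\Psi_{x'}(M_{K'})=\Psi_x(M)$.
\end{itemize}
Note that $\Psi^\beta(\F)$ vanishes wherever $i^*j_*(\F\otimes\K_{-\beta}(t))$ does, so Lemma \ref{L:clean} applies to it.

In the proof of the main theorem, (B) is used only through the next lemma. The argument is that of Andr\'e's deformation principle \cite{Andre}.

\begin{lemma}\label{L:fixed}
Assume \emph{(B)}. Let $q:Z\to S$ be a smooth projective morphism to a smooth connected quasi-projective complex variety. Let $\mathcal N$ be a direct summand of $q_*\one$ whose Betti realisation has constant cohomology sheaves. Then there are $N\in\DM_c(\C)$ and morphisms $\mathcal N\to N_S\to\mathcal N$ whose composite is the identity on the cohomology of every fibre.
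\end{lemma}
\begin{proof}
Let $N$ be the motive of a smooth projective compactification $\overline Z$ of $Z$, and let $\delta=\dim S$. The embedding $Z\to\overline Z\times S$ gives a restriction map $a:N_S\to\mathcal N$ and a Gysin map $c:\mathcal N\to N(\delta)[2\delta]_S$. Fix $s\in S$. By Deligne's theorems on the fixed part and on semisimplicity \cite[\S4]{Deligne}, $a_s$ is surjective and $c_s$ is injective in cohomology. As homological motives are semisimple, there is a correspondence $e:N(\delta)[2\delta]\to N$ such that $a_s\circ e\circ c_s$ is the identity in cohomology. Since $S$ is connected, the same holds for $a\circ e\circ c$ at every point.
\end{proof}

\section{On the motive of a cyclic cover}\label{S:cyclic}

The aim of this section is Proposition \ref{P:cyclic}. Let $X$ be a connected smooth projective complex variety of dimension $n\geq1$. Let $g$ and $g'$ be sections of a very ample line bundle $L$ whose divisors $Y$ and $Y'$ are smooth and transverse. Put
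$$U=X\setminus Y,\qquad b'=(-1)^n\chi(U\setminus Y'),\qquad r=b'+1.$$
For $d\geq1$, let $V=\mathrm H^0(X,L^d)$, viewed as an affine space with generic point $\eta$, and let
$$\pi:\mathcal V=\{(x,f)\in U\times V: f(x)\neq0\}\longrightarrow V.$$
The number $b=(-1)^n\chi(\mathcal V_f)$, for $f$ general, tends to infinity with $d$. We fix $d\geq2r$ such that $b\geq r$, and then $\alpha\in\Q/\Z$ of prime order $m>\max(b,d)$. We compare the motives
$$M'=\RG_c\big(U\setminus Y',\K_\alpha(g'/g)\big)[n]
\qquad\text{and}\qquad
\M=\pi_!\,\K_\alpha(f/g^d)[n].$$
By Lemma \ref{L:pure}, $M'$ and the general fibre of $\M$ are shifted Chow motives. Their realisations lie in degree $0$ and have dimensions $b'$ and $b$.

\begin{lemma}\label{L:spread}
We have $\End(\wedge^r\M_\eta)=E$.
\end{lemma}
\begin{proof}
It suffices to show that $\End(\M_\eta^{\otimes r})$ is spanned by the permutations. For a Kummer motive $\K$ on a variety $T$, write $\CH(T,\K)$ for the corresponding eigenspace of the Chow group of the cover. These groups satisfy localisation and homotopy invariance. They vanish if $(T,\K)$ has a factor $(\Gm,\K_\beta(z))$ with $\beta\neq0$.

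Let $T\subset U^{2r}\times V$ be the $2r$-th fibre power of $\mathcal V$, with coordinates $(x_1,\ldots,x_r,y_1,\ldots,y_r,f)$. Regard $f$ as the function $f/g^d$ on $U$, and put $\K=\K_\alpha(\prod_if(y_i)/f(x_i))$. By Lemma \ref{L:clean} and Poincar\'e duality,
$$\End(\M_\eta^{\otimes r})=\CH^{nr}(T_\eta,\K),$$
and this is a quotient of $\CH^{nr}(T,\K)$.

Stratify $U^{2r}$ according to which of the $2r$ points coincide. Let $S$ be a stratum on which there are $e$ distinct points. Since $d\geq2r$, evaluation at these points maps $V$ onto $\A^e$. Hence $T|_S$ is an affine bundle over $S\times\Gm^e$, and $\K$ is the pullback of $\bigotimes_l\K_{a_l\alpha}(z_l)$. Here $a_l$ is the number of $y_i$ equal to the $l$-th point, minus the number of $x_i$ equal to it. As $|a_l|<m$, we get $\CH(T|_S,\K)=0$ unless all the $a_l$ vanish, that is, unless $S$ lies in the graph $\Gamma_\sigma\subset U^r\times U^r$ of a permutation $\sigma$.

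Every class in $\CH^{nr}(T,\K)$ is therefore supported over $\bigcup_\sigma\Gamma_\sigma$. The preimage of $\Gamma_\sigma$ is irreducible of codimension $nr$, and its class induces $\sigma$ up to sign.
\end{proof}

\begin{lemma}\label{L:det}
Assume \emph{(B)}. There are $N\in\DM_c(\C)$ and a Kummer motive $\mathcal A$ on $\eta$ such that:
\begin{enumerate}
\item an endomorphism $\theta$ of $\wedge^b\M_\eta$ of trace $1$ factors through $N_\eta\otimes\mathcal A$;
\item $\wedge^r\M_\eta$ is a direct summand of $N_\eta\otimes\mathcal A\otimes(\M_\eta^\vee)^{\otimes(b-r)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
On a small enough dense open subset $S\subset V$, the realisation of $\wedge^b\M$ is a local system of rank one. It has finite order, because $\mathrm H_1(S,\Z)$ is generated by small loops around the components of $V\setminus S$ and local monodromy is quasi-unipotent. It is thus the realisation of a Kummer motive $\mathcal A$. After shrinking $S$, Lemma \ref{L:fixed} applies to a shift of $\wedge^b\M\otimes\mathcal A^{-1}$. This gives an endomorphism $\theta$ as in (1), which is the identity in cohomology.

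Coevaluation, antisymmetrisation and evaluation give morphisms
$$\wedge^r\M_\eta\longrightarrow\wedge^b\M_\eta\otimes(\M_\eta^\vee)^{\otimes(b-r)}\longrightarrow\wedge^r\M_\eta.$$
For a vector space of dimension $b$, the corresponding composite is a non-zero scalar. Inserting $\theta\otimes\mathrm{id}$ in the middle, we obtain an endomorphism of $\wedge^r\M_\eta$ with non-zero realisation. It is invertible by Lemma \ref{L:spread}, which proves (2).
\end{proof}

\begin{lemma}\label{L:limit}
Let $f_1\in V$ be general, and pull $\M$ back along $\A^1\to V$, $s\mapsto f_s=g'g^{d-1}+s^{d-1}f_1$. At $s=0$ we have $\Psi^0(\M)=M'$, and $\Psi^\beta(\M)=0$ unless $\beta\in\{0,-\alpha\}$.
\end{lemma}
\begin{proof}
Blow up $Y\times0$ in $X\times\A^1$. The special fibre becomes the reduced divisor $X\cup P$, where $P$ is exceptional. In the two charts, with $v=s/g$ and $w=g/s$, the function $\phi=f_s/g^d$ is
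$$\phi=\frac{g'+v^{d-1}f_1}{g}=\frac{g'w^{d-1}+f_1}{s\,w^d}.$$
So $\mathrm{div}(\phi)=\mathcal D-d\,\mathcal Y-P$, where $\mathcal D$ is defined by the numerators and $\mathcal Y=\{w=0\}$. The divisor $\mathcal D+\mathcal Y+X+P$ has simple normal crossings near the special fibre. Along $X=\{v=0\}$, this holds because $\mathcal D\cap X=Y'$ is transverse to $Y$. Along $P\setminus X$, it follows from Bertini's theorem applied to $f_1$.

The exponents of $\K_\alpha(\phi)\otimes\K_{-\beta}(s)$ along $\mathcal D$, $\mathcal Y$, $X$ and $P$ are
$$\alpha,\qquad-d\alpha,\qquad-\beta,\qquad-\alpha-\beta.$$
The first two are non-zero. So, for $s\neq0$ in a neighbourhood of $0$, the extension by zero $\F$ of $\K_\alpha(\phi)$ is also its direct image. By Lemma \ref{L:clean}, $\Psi^\beta(\F)=0$ unless $\beta\in\{0,-\alpha\}$, and $\Psi^0(\F)$ vanishes on $P\cup Y'$. On the complement $U\setminus Y'$, it is $\K_\alpha(g'/g)$ by (N2). We conclude by projective pushforward.
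\end{proof}

\begin{proposition}\label{P:cyclic}
Assume \emph{(B)}. Let $X$ be a smooth projective variety of pure dimension $n$ over a field. Let $g,g'$ be sections of a very ample line bundle whose divisors $Y,Y'$ are smooth and transverse. If $\alpha$ has sufficiently large prime order, then $\RG_c(X\setminus(Y\cup Y'),\K_\alpha(g'/g))[n]$ is even.
\end{proposition}
\begin{proof}
Descending to a countable field and embedding it in $\C$, we may assume that we are in the situation above. We show that $\wedge^rM'=0$.

The morphisms of Lemma \ref{L:det} are defined over a dense open subset of $V$. Pull them back to the curve of Lemma \ref{L:limit} and apply $\Psi$. Write $\Psi(\M)=M'\oplus M''$, with $M''$ of exponent $-\alpha$. Then
$$\Psi(\wedge^b\M)=\bigoplus_{l=0}^b\wedge^{b-l}M'\otimes\wedge^lM'',$$
and the exponents $-l\alpha$ of the summands are distinct. The motive $\Psi(N\otimes\mathcal A)$ has a single exponent. Since $\Psi(\theta)$ has trace $1$, this exponent is $-l_0\alpha$ for some $l_0\leq b$ such that $\wedge^{b-l_0}M'$ has non-zero realisation. Hence $l_0\geq b-b'$.

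The exponents of $\Psi(\M^\vee)$ are $0$ and $\alpha$. Those of $\Psi(N\otimes\mathcal A\otimes(\M^\vee)^{\otimes(b-r)})$ are therefore among the $(l-l_0)\alpha$ with $0\leq l\leq b-r=b-b'-1$. Here $-b\leq l-l_0\leq-1$, so none of them is zero. By Lemma \ref{L:det}(2), $\Psi^0(\wedge^r\M)=0$. But $\wedge^rM'$ is a direct summand of $\Psi^0(\wedge^r\M)$.
\end{proof}

\section{On the motive of a smooth affine variety}\label{S:affine}

In this section, $\e$ is an auxiliary variable and $\Psi$ denotes nearby cycles at $\e=0$. For a $k$-variety $S$, it is a functor $\DM_c(S_{k(\e)})\to\DM_c(S)$.

\begin{proposition}\label{P:affine}
Assume \emph{(B)}. Let $U$ be a smooth affine variety of pure dimension $n$ over a field $k$. Then $\can:\RG_c(U)[n]\to\RG(U)[n]$ factors through an even motive.
\end{proposition}
\begin{proof}
By resolution of singularities, $U$ has a smooth projective compactification $X$ with a very ample divisor $\{g=0\}$ supported on $X\setminus U$. Choose sections $f_1,f_2$ of the same line bundle whose divisors are smooth and transverse. The sections $g_i=g+\e f_i$ have the same property over $k(\e)$. Let $\F$ be the extension by zero of $\K_\alpha(g_1/g_2)$ to $X_{k(\e)}$, with $\alpha$ as in Proposition \ref{P:cyclic}. Then
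$$A=\RG(X,\Psi\F)[n]=\Psi\big(\RG(X_{k(\e)},\F)[n]\big)$$
is even. Since $g_1/g_2=1$ on $U\times0$, (N2) gives $(\Psi\F)|_U=\one$. Therefore $\can$ factors through $A$.
\end{proof}

\begin{definition}
Let $S$ be a smooth affine $k$-variety. A motive $A\in\DM_c(S)$ is \emph{elementary} if its identity factors through
$$\Psi(\pi_!\one)(i)[n]\longrightarrow\Psi(\pi_*\one)(i)[n]$$
for some integer $i$ and some smooth morphism $\pi:U\to S_{k(\e)}$ of pure relative dimension $n$, with $U$ affine. A motive over a field $k$ is elementary if it is so for $S=\Spec k$.
\end{definition}

\begin{lemma}\label{L:stable}
\begin{enumerate}
\item Elementary motives are stable under direct summands, exterior products and \'etale pullback. They are also stable under restriction to the generic fibre of a morphism $S\to T$, viewed as a variety over $k(T)$.
\item Over a field, they are stable under tensor products and duals.
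\item An elementary motive over the function field of a $k$-curve $C$ extends to an elementary motive on a dense affine open subset of $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
For products, use $\pi\times\pi'$, the K\"unneth formulae over $k(\e)$ and (N3). The rest of (1) follows from smooth base change, (N1) and continuity. Over a field, the morphism $\pi_!\one[n]\to\pi_*\one[n]$ is its own dual up to a Tate twist, and $\Psi$ preserves duals. This gives (2). For (3), a smooth affine variety over $k(C)(\e)$ is the generic fibre of a smooth morphism $U\to C_{k(\e)}$ with $U$ affine. By continuity, the factorisation of the identity extends over a dense open subset of $C$.
\end{proof}

\begin{lemma}\label{L:parity}
Assume \emph{(B)}. An elementary motive over a field is even. If $A$ is elementary on a smooth affine curve $S$, then $\can:\RG_c(S,A)\to\RG(S,A)$ factors through an odd motive.
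\end{lemma}
\begin{proof}
The first assertion follows from Proposition \ref{P:affine} over $k(\e)$ and from (N3). For the second, let $j:S\to\overline S$ be the smooth compactification. By adjunction we have morphisms
$$j_!\Psi(\pi_!\one)\longrightarrow\Psi(j_!\pi_!\one)\longrightarrow\Psi(j_*\pi_*\one)\longrightarrow j_*\Psi(\pi_*\one).$$
Their composite is determined by its restriction to $S$, so it is the natural map. Applying $\RG(\overline S,-)$, we see that $\can$ factors through the image under $\Psi$ of $\RG_c(U)(i)[n]\to\RG(U)(i)[n]$. As $U$ has dimension $n+1$, we conclude by Proposition \ref{P:affine}.
\end{proof}

The next proposition is unconditional. The motives in its proof are limits of middle convolutions \cite{Katz}, and are close to Beilinson's maximal extensions \cite{Beilinson}. Ayoub \cite{AyoubCons} uses limits of hypersurfaces for a similar purpose.

\begin{proposition}\label{P:gen}
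For every field $k$, the elementary motives generate $\DM_c(k)$ as a thick subcategory.
\end{proposition}
\begin{proof}
The subcategory they generate is stable under Tate twists. We show that it contains $\h(X)$ for $X$ smooth and projective, by induction on $n=\dim X$. If $n=0$, then $\h(X)$ is elementary.

Let $n\geq1$, and choose $g,g',Y,Y'$ as in Proposition \ref{P:cyclic}. Let $\widetilde X$ be the blow-up of $Y\cap Y'$. The morphism $t=g'/g:\widetilde X\to\P^1$ is smooth along its fibre $Y$ over $\infty$. Let $\mathcal L$ be the extension by zero of $\K_{1/2}(1+\e t)$ to $\P^1_{k(\e)}$. Since $\RG(\P^1_{k(\e)},\mathcal L)=0$, the exceptional divisor $(Y\cap Y')\times\P^1$ does not contribute to $M=\RG(\widetilde X_{k(\e)},t^*\mathcal L)$. So $M$ is the motive of Lemma \ref{L:pure} for the divisor $g(g+\e g')=0$ on $X_{k(\e)}$, and $\Psi(M)[n]$ is elementary.

By (N2), $\Psi\mathcal L$ restricts to $\one$ on $\A^1$. As $\RG(\P^1,\Psi\mathcal L)=0$, its stalk at $\infty$ is $\RG_c(\A^1)[1]=\one(-1)[-1]$. Now $\Psi(t^*\mathcal L)$ restricts to $\one$ on $\widetilde X\setminus Y$ by (N2), and to $\one(-1)[-1]$ on $Y$ by smooth pullback. We obtain an exact triangle
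$$\RG_c(\widetilde X\setminus Y)\longrightarrow\Psi(M)\longrightarrow\h(Y)(-1)[-1].$$
By induction, $\RG_c(\widetilde X\setminus Y)$ lies in our subcategory. Hence so do $\h(\widetilde X)$ and its summand $\h(X)$.
\end{proof}

\section{On motives over a curve}\label{S:curve}

Throughout this section we assume (B). In \S4.1 we show that $\otimes$-nilpotence can be tested in cohomology theories graded by $\Z/2$. In \S4.2 we show that, in any such theory, a section of an elementary motive over a curve is determined by its value at one place. The two are combined in \S4.3.

\subsection{Periodic realisations}
For an algebraically closed field $F$, let $\kappa=F[u^{\pm1}]$ be the $E_\infty$-ring with $u$ in degree $2$. A \emph{periodic realisation} of $\DM(k)$ is a symmetric monoidal functor $H$ to $\kappa$-modules that preserves colimits. If $k\subseteq\C$, the Betti realisation gives one. The homotopy category of $\kappa$-modules is that of super vector spaces over $F$. Writing $H_i=\pi_i\circ H$, we therefore have $H_1(A)=0$ if $A$ is even, and $H_0(A)=0$ if $A$ is odd.

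We need two general results. The first is the case of height zero of \cite[Theorem D]{BSY}: every non-zero rational $E_\infty$-ring maps to some $\kappa$. The second is due to Iwanari \cite[Remark 1.2 and \S3]{Iwanari}: an even motive $A$ over a field is the image of the standard representation under a symmetric monoidal colimit-preserving functor from the derived $\infty$-category of representations of some $\mathrm{GL}_b$. Let $\cO(A)$ be the image of the regular representation. It is a commutative algebra whose unit is split injective, and $A\otimes\cO(A)$ is a free $\cO(A)$-module of finite rank. As a motive, $\cO(A)$ is a direct sum of summands of the $A^{\otimes i}\otimes(A^\vee)^{\otimes j}$.

\begin{lemma}\label{L:points}
If a morphism $\delta:\one\to Q$ in $\DM_c(k)$ is not $\otimes$-nilpotent, then $H(\delta)\neq0$ for some periodic realisation $H$.
\end{lemma}
\begin{proof}
Let $\Lambda_0=\Sym(Q)\otimes_{\Sym(\one)}\one$ be the algebra obtained from $\Sym(Q)$ by setting $\delta=1$. It is the colimit of the $\Sym^N(Q)$ under multiplication by $\delta$. As $\one$ is compact and $\delta^{\otimes N}\neq0$ for all $N$, its unit is non-zero. The same is then true of
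$$\Lambda=\Lambda_0\otimes\bigotimes_A\cO(A),$$
where $A$ runs through the isomorphism classes of elementary motives, which are even by Lemma \ref{L:parity}.

By Proposition \ref{P:gen}, every module $\Lambda\otimes M$ lies in the localising subcategory generated by $\Lambda$. That subcategory is the category of modules over the non-zero $E_\infty$-ring $\mathrm{R}\Hom(\one,\Lambda)$. Choose a map from this ring to some $\kappa$, and let $H(M)$ be the base change of $\Lambda\otimes M$. Since $\Lambda\otimes\delta$ has a retraction, $H(\delta)\neq0$.
\end{proof}

The following lemma will let us compare two realisations. Compare Mathew's construction of residue fields \cite{Mathew}.

\begin{lemma}\label{L:even}
Let $R$ be a commutative $\kappa$-algebra such that $\pi_0R$ is a field. There is an $R$-module $Q$ such that every $R$-module $M$ with $\pi_1M=0$ is a direct sum of copies of $Q$.
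\end{lemma}
\begin{proof}
Put $Q_0=R$. Let $Q_{l+1}$ be the cone of the map $\bigoplus R[1]\to Q_l$ given by a basis of $\pi_1Q_l$ over $\pi_0R$. This map is bijective on odd homotopy groups. So $Q_l\to Q_{l+1}$ is zero on $\pi_1$ and surjective on $\pi_0$. The colimit $Q$ thus has $\pi_1Q=0$, and $\pi_0Q$ is spanned by the image of $1$.

If $\pi_1M=0$, every map $R\to M$ extends to $Q$, because the obstructions lie in $\pi_1M$. A basis of $\pi_0M$ then gives a map $\bigoplus Q\to M$ that is bijective on homotopy groups.
\end{proof}

\subsection{Sections of elementary motives}
Let $k$ be algebraically closed, let $\overline C$ be a smooth projective connected curve over $k$ with function field $K$, and let $p:\Spec K\to\Spec k$. Choose a uniformiser at each closed point $v$ of $\overline C$. Applying $\Psi_v$ to the counit $p^*p_*M\to M$ gives a morphism of lax symmetric monoidal functors
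$$\ev_v:p_*M\longrightarrow\Psi_v(M).$$
Both functors preserve colimits. We fix a periodic realisation $H$ of $\DM(k)$.

\begin{proposition}\label{P:inj}
If $A$ is an elementary motive over $K$, then $\ev_x:H_0(p_*A)\to H_0(\Psi_xA)$ is injective for every closed point $x$ of $\overline C$.
\end{proposition}
\begin{proof}
Let $s$ be in the kernel. By Lemma \ref{L:stable} and continuity, $A$ extends to an elementary motive on a dense open subset $j:C\to\overline C$ not containing $x$, and $s$ comes from a class in $H_0\RG(C,A)$, again denoted $s$. The curve $\overline C\setminus\{x\}$ is affine. After shrinking $C$, we may thus assume that $C=\phi^{-1}(\Gm)$ for a non-constant $\phi:\overline C\to\P^1$ whose only pole is $x$.

For $v\in\overline C\setminus C$, let $s_v$ be the image of $s$ in $H_0(i_v^*j_*A)$. By (N4), the fibre of $i_v^*j_*A\to\Psi_v^0(A)$ is $\Psi^0_v(A)(-1)[-1]$, which is odd. Hence
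\begin{equation}\label{E:local}
s_v=0\iff\ev_v(s)=0.
\end{equation}
Let $\F$ be the fibre of $j_*A\to i_{x*}i_x^*j_*A$. It is an extension of $A$ to $\overline C$ whose stalk at $x$ is zero. Put $G=\RG(\overline C,\F)$. By \eqref{E:local}, $s$ lifts to a class $\tilde s\in H_0(G)$. Let $\eta\in C(K)$ be the generic point, and let $\rho:G_K\to A_\eta$ be restriction to $\eta$. For every $v$, the map $H\Psi_v(\rho)$ sends $\tilde s$ to $\ev_v(s)$.

We claim that $\rho\otimes\rho$ factors through an odd motive over $K$. Consider the affine $K$-curve
$$Z=\{(t_1,t_2)\in(C\times C)_K:\ \phi(t_1)\,\phi(t_2)=\phi(\eta)^2\},$$
which contains the point $(\eta,\eta)$. Let $C^\circ\subset C$ be the locus where $\phi^2$ is \'etale. Then $Z$ is the generic fibre of $(C\times C)\times_{\Gm}C^\circ\to C^\circ$, and the source of this map is \'etale over $C\times C$. So $Z$ is smooth, and $A\boxtimes A$ is elementary on $Z$ by Lemma \ref{L:stable}.

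Let $\overline Z$ be the closure of $Z$ in $(\overline C\times\overline C)_K$. At a point of $\overline Z\setminus Z$, one of the $\phi(t_i)$ is $0$ and the other is $\infty$, so one of the $t_i$ is $x$. Therefore $\F\boxtimes\F$ vanishes on $\overline Z\setminus Z$, and $\rho\otimes\rho$ is the composite
$$G_K\otimes G_K\to\RG(\overline Z,\F\boxtimes\F)=\RG_c(Z,A\boxtimes A)\xrightarrow{\can}\RG(Z,A\boxtimes A)\to A_\eta\otimes A_\eta.$$
The claim now follows from Lemma \ref{L:parity} over the field $K$.

Since $H_0\Psi_v$ kills odd motives, we get $\ev_v(s)\otimes\ev_v(s)=0$, and so $\ev_v(s)=0$, for every $v$. By \eqref{E:local}, $s$ lifts to $H_0\RG_c(C,A)$. A second application of Lemma \ref{L:parity} gives $s=0$.
\end{proof}

\subsection{The main results}

\begin{theorem}\label{T:points}
Assume \emph{(B)}, and let $k$, $\overline C$, $K$ and $H$ be as in \S4.2. For a morphism $\gamma$ in $\DM_c(K)$, the vanishing of $H\Psi_x(\gamma)$ does not depend on the closed point $x\in\overline C$.
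\end{theorem}
\begin{proof}
By duality we may assume that $\gamma$ has the form $\one\to P$. By Proposition \ref{P:gen}, $P$ lies in the thick subcategory generated by finitely many elementary motives $A_i$. Put
$$\cO=\bigotimes_i\cO(A_i),\qquad R=H(p_*\cO),\qquad R_x=H(\Psi_x\cO).$$
By Lemma \ref{L:stable}, $\cO$ is a direct sum of elementary motives. So $\pi_1R_x=0$, and the algebra map $\ev_x:R\to R_x$ is injective on $\pi_0$ by Proposition \ref{P:inj}. The functor $H_0\Psi_x$ induces a fibre functor on the representations of a product of general linear groups, and $\pi_0R_x$ is the coordinate ring of the corresponding torsor over $F$. It is therefore a domain, and so is $\pi_0R$.

Let $R'$ and $R'_x$ be obtained from $R$ and $R_x$ by inverting the non-zero elements of $\pi_0R$. Then $\pi_0R'$ is a field, $R'_x\neq0$ and $\pi_1R'_x=0$. By Lemma \ref{L:even}, $R'_x$ is a non-empty direct sum of copies of an $R'$-module $Q$ that does not depend on $x$.

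For an $\cO$-module $\mathcal N$, there is a natural map $H(p_*\mathcal N)\otimes_RR_x\to H(\Psi_x\mathcal N)$. It is an isomorphism for $\mathcal N=\cO$, hence on the thick subcategory generated by $\cO$. This subcategory contains $P\otimes\cO$. Writing $\nu=H(p_*(\gamma\otimes\cO))$, we obtain
$$\nu\otimes_RR'_x\;\cong\;H\Psi_x(\gamma)\otimes_\kappa R'_x.$$
Thus $H\Psi_x(\gamma)=0$ if and only if $\nu\otimes_RQ$ is zero on homotopy groups. This condition does not involve $x$.
\end{proof}

\begin{theorem}\label{T:main}
Assume \emph{(B)}. Let $k$ be a field of characteristic zero, and let $x$ be a rational point of a smooth connected $k$-curve $C$ with function field $K$. A morphism $\gamma$ in $\DM_c(K)$ is $\otimes$-nilpotent if and only if $\Psi_x(\gamma)$ is. In particular, $\Psi_x:\DM_c(K)\to\DM_c(k)$ is conservative.
\end{theorem}
\begin{proof}
One direction follows from (N3). Suppose that $\Psi_x(\gamma)$ is $\otimes$-nilpotent. We may assume that $\gamma$ has source $\one$. It extends to a morphism of dualisable motives over a dense open subset of $C$.

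Let $k'$ be an algebraic closure of $K$, and let $\gamma'$ be the pullback of $\gamma$ to the function field of $C_{k'}$. The generic point of $C$ defines a closed point $y$ of $C_{k'}$. By (N1) and (N2),
$$\Psi_x(\gamma')=\Psi_x(\gamma)_{k'}\qquad\text{and}\qquad\Psi_y(\gamma')=\gamma_{k'}.$$
Every periodic realisation of $\DM(k')$ kills the first morphism, and hence the second by Theorem \ref{T:points}. By Lemma \ref{L:points}, $\gamma_{k'}$ is $\otimes$-nilpotent, and so is $\gamma$.

Finally, if $\Psi_x(M)=0$, then the identity of $M$ is $\otimes$-nilpotent. So $M^{\otimes N}=0$ for some $N$, and $M=0$ because $M$ is dualisable.
\end{proof}

\begin{remark}
A finite-dimensional Chow motive whose cohomology lies in a single degree is even or odd according to that degree. So Kimura's conjecture also implies the conclusion of Proposition \ref{P:cyclic}, and it may replace (B) in Theorems \ref{T:main} and \ref{T:family}.
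\end{remark}

\section{Applications}\label{S:app}

\subsection{Cycles in smooth families}

\begin{theorem}\label{T:family}
Assume \emph{(B)}. Let $f:X\to B$ be a smooth projective morphism to a smooth connected complex variety, and let $\gamma\in\CH^i(X)$. If the restriction of $\gamma$ to one closed fibre is smash-nilpotent, then so is its restriction to every closed fibre.
\end{theorem}
\begin{proof}
Any two points of $B$ lie in the image of a smooth connected curve, so we may assume that $B$ is a curve. View $\gamma$ as a morphism $\one\to f_*\one(i)[2i]$ of dualisable motives. By (N2), $\Psi_b(\gamma)=\gamma|_{X_b}$. By Theorem \ref{T:main}, this is $\otimes$-nilpotent if and only if the restriction of $\gamma$ to the generic fibre is.
\end{proof}

\subsection{Finite-dimensionality}
Let $f:X\to C$ be a flat projective morphism from a smooth variety to a smooth connected curve with function field $K$. We say that $f$ is \emph{semistable} at $x$ if $X_x$ is a reduced divisor with simple normal crossings. Its \emph{strata} are the intersections of its components. A smooth fibre is allowed.

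\begin{lemma}\label{L:strata}
If $f$ is semistable at $x$, then $\Psi_x\h(X_K)$ lies in the thick subcategory generated by the Tate twists of the motives of the strata.
\end{lemma}
\begin{proof}
That subcategory is stable under duals and contains $\RG(X_x)$, by the Mayer--Vietoris triangles. It therefore contains $\RG(X_x,i^*j_*\one)$, which is the cone of a morphism to $\RG(X_x)$ from a shifted twist of its dual. By Lemma \ref{L:clean}, only the exponent $0$ occurs in $\Psi_x\h(X_K)$. So this motive is a filtered colimit of iterated extensions of twists of $\RG(X_x,i^*j_*\one)$. Being compact, it is a summand of one of them.
\end{proof}

\begin{theorem}\label{T:Kimura}
Assume \emph{(B)}. Let $f:X\to C$ be defined over $\C$ and semistable at $x$. If the strata of $X_x$ have finite-dimensional motives, then so does every smooth fibre of $f$. In particular, finite-dimensionality is invariant in smooth projective families over a connected base.
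\end{theorem}
\begin{proof}
Let $\mathcal T\subset\DM_c(\C)$ be the thick tensor subcategory generated by the finite-dimensional Chow motives. An endomorphism in $\mathcal T$ with zero Betti realisation is nilpotent. We recall the argument; compare \cite{Wildeshaus}. Homologically trivial endomorphisms of finite-dimensional Chow motives are nilpotent \cite{Kimura}, and homological motives are semisimple. So the weight complex of an object of $\mathcal T$ can be chosen with finite-dimensional terms and homologically trivial differentials. The realisations of its terms then make up the weight-graded pieces of the realisation of the object. Our endomorphism is thus nilpotent on each term, and hence nilpotent by \cite[Theorem 3.3.1]{BondarkoW}.

Now let $\nu$ be a homologically trivial endomorphism of a summand of a tensor power of $\h(X_K)$. By Lemma \ref{L:strata}, $\Psi_x(\nu)$ lies in $\mathcal T$. Its Betti realisation is zero, for instance by Theorem \ref{T:points}. So $\Psi_x(\nu^N)=0$ for some $N$. By Theorem \ref{T:main}, $\nu^N$ is $\otimes$-nilpotent, and therefore nilpotent \cite{Voevodsky, AK}.

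It follows that the sum of the even K\"unneth projectors lifts to an idempotent of $\h(X_K)$. Let $M^+\oplus M^-$ be the resulting decomposition. For $N$ large, the identities of $\wedge^NM^+$ and $\Sym^NM^-$ are homologically trivial, hence nilpotent, hence zero. So $\h(X_K)$ is finite-dimensional, and the same holds for the smooth fibres by specialisation.
\end{proof}

For example, (B) implies that every projective complex K3 surface has a finite-dimensional motive. Indeed it deforms to one of Picard number $20$, for which this is known \cite{Pedrini}. The next corollary concerns one of the hypotheses on fibres made in \cite[\S6]{Vial}.

\begin{corollary}\label{C:fg}
Assume \emph{(B)}, and let $f:X\to B$ be as in Theorem \ref{T:family}. If $\CH_*(X_b)$ is a finite-dimensional vector space for one $b\in B(\C)$, then it is so for all $b$.
\end{corollary}
\begin{proof}
We may assume that $B$ is a curve. The hypothesis at a point $x$ means that $\h(X_x)$ is a sum of Lefschetz motives \cite{VialRep}. The cohomology of every fibre is then of Hodge--Tate type, so the monodromy is finite. After a finite \'etale base change it is trivial. Lemma \ref{L:fixed} gives a correspondence $\h(X_x)\to N\to\h(X_b)$ that is an isomorphism of homological motives. Both sides are finite-dimensional by Theorem \ref{T:Kimura}, so it is an isomorphism of Chow motives.
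\end{proof}

\subsection{Voevodsky's conjecture}
Let $f:X\to B$ be a smooth projective morphism to a smooth connected quasi-projective variety over $\Qb$. We say that $f$ \emph{degenerates totally} if there are a function field $K/\Qb$ in one variable, a point of $B(K)$ and a place $x$ of $K$ such that $\Psi_x\h(X_K)$ is a mixed Tate motive. By (N5), we are free to replace $K$ with a large enough finite extension.

\begin{theorem}\label{T:Voev}
Assume \emph{(B)}. Suppose that $f$ degenerates totally, and let $b\in B(\C)$ lie over the generic point of $B$. Then every numerically trivial cycle on a power of $X_b$ is smash-nilpotent.
\end{theorem}
\begin{proof}
We first note that a morphism $\delta:\one\to Q$ of mixed Tate motives over $\Qb$ with zero Betti realisation satisfies $\delta^{\otimes2}=0$. By Borel's theorem, these motives carry a $t$-structure whose heart is stable under tensor products, has cohomological dimension one, and has a faithful Betti realisation \cite{Levine}. So $Q$ is the sum of its shifted cohomology objects. The component of $\delta$ in degree $0$ vanishes, and the square of its component in degree $1$ lies in an $\mathrm{Ext}^2$.

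The fibre powers of $f$ also degenerate totally, so it suffices to treat a numerically trivial cycle $\gamma$ on $X_b$. It is homologically trivial by (B). It is defined over the function field of a smooth connected $\Qb$-variety $T$ that is projective and surjective over $B$. Extend $\gamma$ to $X\times_BT$ by taking closures. The extension is homologically trivial on every fibre.

After enlarging $K$, the given point of $B(K)$ lifts to $T(K)$. Then $\Psi_x(\gamma_K)$ is a morphism of mixed Tate motives, with zero Betti realisation by Theorem \ref{T:points}. It is thus $\otimes$-nilpotent, and so is $\gamma_K$ by Theorem \ref{T:main}. Embedding $K$ in $\C$, we see that $\gamma$ is smash-nilpotent on one closed fibre over $T_\C$. We conclude by Theorem \ref{T:family}.
\end{proof}

\begin{corollary}\label{C:Voev}
Assume \emph{(B)}. Voevodsky's conjecture holds for all powers of each of the following complex varieties:
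\begin{itemize}
\item a very general hypersurface of any degree and dimension;
\item a very general curve of any genus;
\item a very general abelian variety of any dimension and polarisation type;
\item a very general polarised K3 surface of any degree.
\end{itemize}
\end{corollary}
\begin{proof}
We check that the universal families, with level structures in the last three cases, degenerate totally.

For hypersurfaces, take an integral convex function $v$ that induces a unimodular triangulation of the Newton simplex. The equation $\sum_at^{v(a)}z^a=0$ defines a toroidal degeneration whose open strata are complements of hyperplane arrangements \cite{Mikhalkin}. After a base change and a toric resolution \cite{KKMS}, it is semistable, and its open strata are products of such complements with tori. Lemma \ref{L:strata} applies.

For curves of genus $g$, apply the same lemma to a smoothing of two smooth rational curves meeting at $g+1$ points. In particular, an elliptic curve $\mathcal E$ over $K$ with non-constant $j$-invariant degenerates totally. Its powers carry polarisations of every type, which settles the case of abelian varieties.

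For K3 surfaces, start from a polarised surface of Picard number $20$. Its transcendental plane and a non-zero rational isotropic vector orthogonal to the polarisation span a rational isotropic space of signature $(2,1)$. This space defines a curve in the moduli space, whose geometric generic member has Picard number $19$. That surface has a Shioda--Inose structure \cite{Morrison}, with abelian surface isogenous to some $\mathcal E\times\mathcal E$ as above. Its motive is therefore a sum of Lefschetz motives and a summand of $\h(\mathcal E\times\mathcal E)$ \cite{Pedrini}.
\end{proof}

\end{document}
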